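\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}

\def\kk{\pmb k}
\def\Ring{\mathfrak R}
\def\Hyp{\mathfrak H}
\def\II{\mathfrak I}
\def\PP{\mathfrak P}
\def\XX{\mathcal X}
\def\ZZ{\mathcal Z}
\def\t{\otimes}
\def\Tor{\operatorname{Tor}}
\def\Hom{\operatorname{Hom}}
\def\HH{\operatorname{H}}
\def\TT{\operatorname{T}}
\def\im{\operatorname{im}}
\def\coker{\operatorname{coker}}
\def\ann{\operatorname{ann}}
\def\grade{\operatorname{grade}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{data}[theorem]{Data}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{chunk}[theorem]{}
\numberwithin{equation}{theorem}

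\begin{document}

\title[Non-rigid Artinian Gorenstein quotients]{Non-rigid Artinian Gorenstein quotients of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that rigidity of Tor fails for modules of finite length and finite projective dimension over complete intersections. The module of finite length can be taken to be an Artinian Gorenstein quotient ring, and the second module a regular quotient ring. In particular, there is a six-generated ideal $I$ in an Artinian Gorenstein local ring $R$ whose first Koszul homology is free of rank four over $R/I$, and whose two-step Tate complex has homology exactly in degrees zero and two. We also obtain two zero-dimensional subschemes of a complete intersection surface whose only non-zero higher Tor is $\Tor_2$.
\end{abstract}

\maketitle

\section{Introduction.}

A finitely generated module $M$ over a local ring is \emph{rigid} if, for each finitely generated module $N$, the vanishing of $\Tor_i(M,N)$ forces the vanishing of $\Tor_j(M,N)$ for all $i\le j$. Auslander \cite{Au61} and Lichtenbaum \cite{Li66} proved that modules over regular local rings are rigid. Peskine and Szpiro \cite{PS73} conjectured that every module of finite projective dimension is rigid, and Heitmann \cite{He93} found a counterexample. The case of complete intersections is recorded as a long-standing problem in \cite{CT18}. We study this problem for modules of \emph{finite length}. Corollary~\ref{nonrigid} produces a complete intersection with an Artinian Gorenstein quotient $R$ of finite projective dimension, and a regular quotient $N$, such that
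$$\Tor_1(R,N)=0\quad\text{and}\quad \Tor_2(R,N)\ne0.$$

Our point of departure is the work of Kustin and \c{S}ega \cite{KS18} on quasi-complete intersection (q.c.i.) ideals. They identify the homology of the two-step Tate complex of an ideal $I$ with a Tor taken over a pair of nested complete intersections. From this they deduce that, under a hypothesis on the grade of $I$, a two-step Tate complex which is exact in high degrees must be acyclic. The first homology of that complex always vanishes; so the role of the hypothesis on the grade is to stand in for rigidity of Tor. Corollary~\ref{Tate} shows that the hypothesis cannot be removed, even when the ring is Artinian Gorenstein and the first Koszul homology is free.

Finite length places severe restrictions on an example. In our situation $N$ has codimension two and $\Tor_i(R,N)$ vanishes for $3\le i$. Thus, the vanishing of $\Tor_1$ makes the intersection multiplicity of $R$ and $N$ positive, although $\dim R+\dim N$ is less than the dimension of the ambient ring. No graded example behaves in this way; see Remark~\ref{sharp}. The first modules with an unexpected non-zero multiplicity were found by Dutta, Hochster, and McLaughlin \cite{DHM85}, and their module is the source of Ma's recent counterexamples \cite{Ma26} to the dimension inequality and the grade conjecture. Here a non-zero alternating sum is not enough; one of its terms has to be removed entirely.

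The proof has three parts. In Section~\ref{curves} we use configurations of curves on the quadric of \cite{DHM85} to build modules whose middle Tors are arbitrarily small in comparison with the outer Tors. In Sections~\ref{compressed} and \ref{operators} we use compressed Gorenstein algebras to build a module which absorbs these small errors at the price of one more equation. In Section~\ref{mainsection} we glue the two constructions together and convert the resulting module into a ring. That last step is a variation on Smoke's method \cite{Sm87} for replacing a perfect module with a cyclic one. We do not decide Quillen's conjecture on Andr\'e--Quillen homology, which motivates the study of q.c.i.\ ideals in \cite{AHS13,KS18}.

\tableofcontents

\section{Notation, terminology, and preliminary results.}

\subsection{Conventions.}

\begin{chunk}
Throughout the paper $\kk$ is an infinite field of any characteristic. Unadorned tensor products are formed over $\kk$, and $(-)^\vee=\Hom_{\kk}(-,\kk)$. A module over a quotient of a polynomial ring is said to have \emph{finite length} if it is finite dimensional over $\kk$ and the variables act nilpotently. We write $\mu$ for the minimal number of generators, and $K_1(I)$ for the first Koszul homology of a minimal generating set of $I$. A \emph{general} element of a vector space is one taken from a suitable non-empty Zariski open set.
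\end{chunk}

\subsection{The two-step Tate complex.}

\begin{chunk}\label{tate}
Let $K$ be the Koszul complex on $x_1,\dots,x_{\mathfrak f}$, with exterior variables $X_i$ and $\partial X_i=x_i$, and let $e_1,\dots,e_{\mathfrak g}$ be $1$-cycles of $K$. The associated \emph{Tate complex} is obtained from $K$ by adjoining divided power variables $w_j$ of degree two, with $\partial w_j=e_j$.

Suppose that $x_1,\dots,x_{\mathfrak f}$ is a regular sequence in a Noetherian ring $Q$, and that the elements $f_j=\sum_ic_{ij}x_i$ also form a regular sequence. By \cite[Thm.~4]{T57}, the Tate complex over $Q/(f)$ on the cycles $e_j=\sum_ic_{ij}X_i$ is a free resolution of $Q/(x)$.
\end{chunk}

\begin{chunk}\label{KS}
Let $I$ be an ideal of a local ring. Take the $x_i$ to be minimal generators of $I$, and take the $e_j$ to represent minimal generators of $K_1(I)$. The result is the \emph{two-step Tate complex} of $I$. It is acyclic exactly when $I$ is a q.c.i.\ ideal \cite[Thm.~1]{BMR98}. According to \cite[Cor.~7.1]{KS18}, if
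\begin{equation}\label{hyp}
0\le \mu(I)-\mu(K_1(I))\le \grade I
\end{equation}
and this complex is exact in all large degrees, then $I$ is a q.c.i.\ ideal.
\end{chunk}

\subsection{Duality.}

\begin{observation}\label{dual}
Let $\Ring$ be a Gorenstein local $\kk$-algebra with residue field $\kk$, and let $N$ be a regular quotient of $\Ring$ with $r=\dim \Ring-\dim N$. Let $M$ be a module of finite length with $\Tor_i^{\Ring}(M,N)=0$ for $0\ll i$. Then $M$ has finite projective dimension, and there are natural isomorphisms
$$\Tor_i^{\Ring}(M^\vee,N)\cong\Tor_{r-i}^{\Ring}(M,N)^\vee.$$
\end{observation}

\begin{proof}
The complex $M\t^{\mathbf L}_{\Ring}\kk\simeq(M\t^{\mathbf L}_{\Ring}N)\t^{\mathbf L}_N\kk$ has bounded homology because $N$ is regular. This proves the first assertion. Local duality over $\Ring$, and then over $N$, gives
$$M^\vee\t^{\mathbf L}_{\Ring}N\simeq \mathbf R\!\Hom_N(M\t^{\mathbf L}_{\Ring}N,N)[\dim\Ring]\simeq (M\t^{\mathbf L}_{\Ring}N)^\vee[r].\qedhere$$
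\end{proof}

\section{Koszul cycles over compressed Gorenstein algebras.}\label{compressed}

The algebras in this section have few Koszul homology classes and many Koszul boundaries. We use the boundaries to move representing cycles into orthogonal position.

\begin{data}\label{A}
Let $A=\kk[a_1,a_2,a_3]$, let $\mathfrak a$ be its homogeneous maximal ideal, and let $a$ be the vector $(a_1,a_2,a_3)$. If $Y$ is an $A$-module, then $\HH_i(Y)$ is the homology of the Koszul complex
$$0\to Y\xrightarrow{\ a\ }Y^3\xrightarrow{a\times-}Y^3\xrightarrow{a\cdot-}Y\to0.$$
One has $\HH_i(Y^\vee)\cong\HH_{3-i}(Y)^\vee$. When $Y$ is graded, the \emph{degree} of a chain is the degree of its entries.

Let $250\le d$ and $\beta=2d+3$. The lower bound on $d$ ensures that
\begin{equation}\label{big}
60\beta+8<\dim A_{d-1}.
\end{equation}
Extend a non-zero functional $\phi$ on $A_{2d}$ by zero to all of $A$, and let $J$ be the largest ideal contained in $\ker\phi$. The ring $Z=A/J$ is Gorenstein, and the form $\phi(gg')$ identifies $Z$ with $Z^\vee$. We call $Z$ \emph{compressed of middle degree $d$} if $J_j=0$ for $j\le d$; see \cite{Ia84}.
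\end{data}

\begin{observation}\label{betti}
If $\phi$ is general, then $Z$ is compressed. If $Z$ is compressed, then $\HH_0(Z)$ and $\HH_3(Z)$ have dimension one, and $\HH_1(Z)$ and $\HH_2(Z)$ have dimension $\beta$ and are concentrated in degree $d$. The rule $z\mapsto a\cdot z$ identifies $\HH_1(Z)$ with $J_{d+1}$.
\end{observation}

\begin{proof}
The ring $Z$ is compressed if and only if $\phi(gg')$ is non-degenerate on $A_d$. This open condition holds when $\phi$ is the sum of the evaluations at $\dim A_d$ points which impose independent conditions on $A_d$. In degrees less than $d$ the modules $\HH_1$ and $\HH_2$ of $Z$ agree with those of $A$; hence they vanish. By duality they also vanish in degrees more than $d$. Finally, $\HH_1(Z)=J/\mathfrak aJ$ and $\dim J_{d+1}=\dim A_{d+1}-\dim A_{d-1}=\beta$.
\end{proof}

Let $H\subseteq A_{d+1}$ be a subspace. We call a subspace $W\subseteq A_d$ \emph{$H$-tame} if the only $\xi\in W^3$ with $a\times\xi\in H^3$ is $\xi=0$.

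\begin{lemma}\label{move}
Let $W$ be $H$-tame, let $z\in A_d^3$, and let $U\subseteq A_{d-1}$ be a subspace with
$$3\dim H+9\dim W+8<\dim U.$$
If $\eta\in U^3$ is general, then $W$ and the entries of $z'=z+a\times\eta$ span an $H$-tame space.
\end{lemma}

\begin{proof}
A vector with entries in this span has the form $w+gz'$, where $w\in W^3$ and $g$ is a $3\times3$ matrix of scalars. It is enough to find $\eta$ for which no non-zero $g$ satisfies
\begin{equation}\label{bad}
a\times g(z+a\times\eta)\in(H+A_1W)^3.
\end{equation}
We count dimensions over the algebraic closure of $\kk$. Fix $g\ne0$. The map $\eta\mapsto a\times g(a\times\eta)$ is given by a matrix of quadrics. If that matrix were zero, then the bilinear form $g$ would vanish on the plane $p^\perp$ for each non-zero vector $p$. Any two vectors lie in such a plane; so the matrix is not zero. Consequently the map has rank at least $\dim U$ on $U^3$. The solutions $\eta$ of (\ref{bad}), if there are any, therefore form an affine space of codimension at least $\dim U-3\dim H-9\dim W$, and this number exceeds $8$. As $g$ varies in $\mathbb P^8$, these spaces do not fill a dense subset of $U^3$.
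\end{proof}

\begin{proposition}\label{orth}
Let $Z$ be compressed of middle degree $d$. There are cycles $z_0,\dots,z_{\beta-1}$ in $A_d^3=Z_d^3$ such that
\begin{enumerate}[\rm(a)]
\item their classes form a basis of $\HH_1(Z)$;
\item if $i\ne j$, then each entry of $z_i$ annihilates each entry of $z_j$ in $Z$; and
\item the entries of $z_0$ form a regular sequence in $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $H=J_{d+1}$ and fix a basis of $\HH_1(Z)$. We choose representatives one at a time, and we keep the span $W$ of the entries already chosen $H$-tame. At each stage $\dim W\le3\beta$.

Let $z$ represent the first class, and put $z_0=z+a\times\eta$ for a general $\eta\in A_{d-1}^3$. Lemma~\ref{move} gives tameness. The vector $z_0$ can vanish at a point of $\mathbb P^2$ only if the point lies on the curve $a\cdot z=0$, and vanishing at such a point imposes two independent conditions on $\eta$. Hence the entries of $z_0$ have no common zero, and (c) holds.

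Suppose that some of the cycles have been chosen. Tameness says that the ideal $WZ$ has no non-zero $2$-cycle of degree $d$. Thus $\HH_2(WZ)\to\HH_2(Z)$ is zero, and $\HH_2(Z)\to\HH_2(Z/WZ)$ is injective. Dualize to see that $\HH_1(0:_ZW)\to\HH_1(Z)$ is surjective. The next class therefore has a representative $z$ of degree $d$ whose entries annihilate $W$. The space
$$U=\{g\in A_{d-1}\mid \phi(gA_1W)=0\}$$
has codimension at most $9\beta$. By (\ref{big}), Lemma~\ref{move} applies to $z$ and $U$. The entries of the resulting cycle $z'$ still annihilate $W$.
\end{proof}

\begin{proposition}\label{pair}
There are compressed algebras $A/J'$ and $A/J''$ of middle degree $d$ with the following properties. Put $X=A/J'\oplus A/J''$ and $X^\circ=A\cdot(1,-1)\subseteq X$. Grade $X^\vee$ by means of $X^\vee\cong X$.
\begin{enumerate}[\rm(a)]
\item The map $\HH_1(X)\to\HH_1(X/X^\circ)$ is injective.
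\item There is a graded submodule $X^\bullet$ of $X$ which contains $X^\circ$, such that both $\HH_1(X^\bullet)\to\HH_1(X)$ and $\HH_1((X/X^\bullet)^\vee)\to\HH_1(X^\vee)$ are surjective.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $J'$. For each non-zero $f\in J'_{d+1}$, the functionals on $A_{2d}$ which kill $fA_{d-1}$ form a space of codimension $\dim A_{d-1}$. This number exceeds $\beta$; so a general functional gives a compressed algebra $A/J''$ with $J'_{d+1}\cap J''_{d+1}=0$. Addition identifies $X/X^\circ$ with $A/(J'+J'')$, and (a) follows from Observation~\ref{betti}.

Put $H=J'_{d+1}\oplus J''_{d+1}$. Apply Lemma~\ref{move} a total of $2\beta$ times, with $U=A_{d-1}$; this is permitted by (\ref{big}). We obtain an $H$-tame space $W$ which contains the entries of cycles representing bases of $\HH_1(A/J')$ and $\HH_1(A/J'')$. Let $X^\bullet$ be the kernel of the addition map $X\to A/(J',J'',W)$. The first map of (b) is surjective by the choice of $W$.

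The second map of (b) is dual to $\HH_2(X)\to\HH_2(X/X^\bullet)$. Let $(\xi',\xi'')$ be a $2$-cycle of degree $d$ whose class lies in the kernel of this map. Then $\xi'+\xi''=w+ha$ for some $w\in W^3$ and $h\in A_{d-1}$. It follows that $a\times w=a\times\xi'+a\times\xi''$ is in $H^3$; hence $w=0$. Now $a\times\xi'=-a\times\xi''$ has its entries in $J'_{d+1}\cap J''_{d+1}=0$. Thus $\xi'$ and $\xi''$ are cycles over $A$, and therefore they are boundaries.
\end{proof}

\section{Three commuting operators.}\label{operators}

Let $c=(c_1,c_2,c_3)$ be a triple of endomorphisms of an $A$-module, with $a\cdot c=0$. Exterior multiplication by $c$ induces maps $\HH_i\to\HH_{i+1}$. The goal of this section is Proposition~\ref{gadget}, which supplies a commuting triple for which two of these maps are as large as we need.

\begin{data}\label{G}
Fix $d_0=250$, $d=501$, and $s=2d+1$. Put $\beta_0=2d_0+3$, $\beta=2d+3$, and
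$$B=A/(a_1^s,a_2^s,a_3^s).$$
Let $Z$, $\phi$, and $z_0,\dots,z_{\beta_0-1}$ be as in Proposition~\ref{orth}, for the middle degree $d_0$. Let $X$ be as in Proposition~\ref{pair}, for the middle degree $d$. Both $Z$ and $X$ are $B$-modules. Define $\iota:B\to X$ by $\iota(1)=(1,-1)$. Notice that $\HH_0(\iota)$ is injective and $\HH_3(\iota^\vee)$ is surjective.

Let $0<n$ and $0\le m$ be multiples of $\beta_0-1$, with $4\beta m\le n$. Define positive integers $\nu$ and $h$ by
\begin{equation}\label{h}
h=n+3m+\nu=4\beta m+\beta_0\nu.
\end{equation}
Put $\XX=X^m\oplus(X^\vee)^m$, $\ZZ=Z^\nu$, and
$$G=B^n\oplus\XX\oplus\ZZ\oplus(B^\vee)^n.$$
The evaluation pairings and $\phi$ give a non-degenerate symmetric form $\langle\ ,\ \rangle$ on $G$ for which $A$ acts by self-adjoint operators. Consider the submodule and the quotient
\begin{align*}
G^-&=X^m\oplus(\ker\iota^\vee)^m\oplus\ZZ\oplus(B^\vee)^n\quad\text{and}\\
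G^+&=G/(G^-)^\perp=B^n\oplus(\coker\iota)^m\oplus(X^\vee)^m\oplus\ZZ.
\end{align*}
They are dual to one another, and $\dim\HH_0(G^+)=\dim\HH_3(G^-)=h$.
\end{data}

\begin{proposition}\label{gadget}
In the setting of Data~{\rm\ref{G}}, there are commuting nilpotent endomorphisms $c_1,c_2,c_3$ of $G$ such that
\begin{enumerate}[\rm(a)]
\item $a\cdot c=0$, and each $c_l$ factors as $G\to G^+\xrightarrow{\tilde c_l}G^-\to G$;
\item multiplication by $c$ gives an injection $\HH_0(G^+)\to\HH_1(G^+)$ and a surjection $\HH_2(G^-)\to\HH_3(G^-)$; and
\item there is an element $\sigma\in G^-$, with non-zero image in $\HH_0(G^+)$, such that $c_l\sigma=z_{0,l}\sigma$ for each $l$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first list $n+3m$ homomorphisms $\psi_t:G\to A/\mathfrak a^{d+1}$. There is the natural projection from each copy of $B$, the addition map from each copy of $X$, and the two projections from each copy of $X^\vee\cong A/J'\oplus A/J''$. Each $\psi_t$ is zero on the other summands, and each factors through $G^+$. Choose elements $g_t$ of degree zero in $B^n\oplus\XX$ with $\psi_{t'}(g_t)=\delta_{tt'}$. The $g_t$, together with the identity elements of the copies of $Z$, give a basis of $\HH_0(G^+)$.

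Next we list some $1$-cycles. In each copy of $X$ take $2\beta$ cycles of degree $d$, with entries in $X^\bullet$, which represent a basis of $\HH_1(X)$. Do the same in each copy of $X^\vee$, with entries in $(X/X^\bullet)^\vee\subseteq\ker\iota^\vee$. In each copy of $Z$ take $z_1,\dots,z_{\beta_0-1}$. By (\ref{h}) there are $n+3m$ cycles on the list. Label them $z^t$ in such a way that each cycle in $\XX$ is matched with a map $\psi_t$ which comes from a copy of $B$. This is possible because $4\beta m\le n$.

Define
$$\alpha_l(g)=\sum_{z^t\text{ in }\XX}\psi_t(g)z^t_l\quad\text{and}\quad
\alpha'_l(g)=\sum_{z^t\text{ in }\ZZ}\psi_t(g)z^t_l.$$
These formulas make sense because $\mathfrak a^{d+1}$ annihilates each $z_l^t$. Let $\zeta_l$ be multiplication by $z_{0,l}$ on $\ZZ$, and zero on the other summands. Use $^*$ for adjoints and put
$$c_l=\alpha_l+\alpha_l^*+\alpha'_l+{\alpha'_l}^*+\zeta_l.$$
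The operator $c_l$ is self-adjoint. Each of the triples $\alpha$, $\alpha'$, and $\zeta$ satisfies (a), and condition (a) is preserved by taking adjoints. Hence $c$ satisfies (a).

We show that the $c_l$ commute. Put $G'=\XX_{>d}\oplus(B^\vee)^n$. The maps $\psi_t$ vanish on $G'$, and the images of $\alpha_l$ and $\alpha_l'$ are orthogonal to $G'$. Thus
\begin{equation}\label{kill}
c_l(G')=0.
\end{equation}
The map $\alpha_l$ vanishes on $\XX\oplus\ZZ\oplus(B^\vee)^n$, and $\alpha'_l$ vanishes on $\XX_{>d_0}\oplus\ZZ\oplus(B^\vee)^n$. It follows that the images of $\alpha_l^*$ and ${\alpha'_l}^*$ lie in $G'$. The images of $\alpha_1,\alpha_2,\alpha_3$ lie in $\XX_{\ge d}$, and they span an isotropic subspace because $X^\bullet$ is orthogonal to $(X/X^\bullet)^\vee$. Hence each $c_l$ kills these images as well.

Put $b_l=\alpha_l'+\zeta_l$. The image of $b_l$ lies in $\ZZ$, and $c_l$ agrees with $b_l^*$ on $\ZZ$. We have shown that $c_lc_{l'}=b_l^*b_{l'}$; that is,
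$$\langle c_lc_{l'}g,g'\rangle=\langle b_{l'}g,b_lg'\rangle.$$
In a given copy of $Z$, the components of $b_lg$ and $b_lg'$ have the form $\sum_ir_iz_{i,l}$ and $\sum_ir_i'z_{i,l}$, where $r_i$ and $r_i'$ do not depend on $l$. By Proposition~\ref{orth}(b), this copy contributes $\sum_i\phi(r_ir_i'z_{i,l'}z_{i,l})$ to the right side. That expression is symmetric in $l$ and $l'$; so $c_lc_{l'}=c_{l'}c_l$. The operators are nilpotent because $c_lc_{l'}(G)\subseteq c_l(\ZZ)$ and $c_l(\ZZ_{\ge j})\subseteq\ZZ_{>j}+G'$.

We prove (b). A $1$-cycle with entries in $G'$ is zero in $\HH_1(G^+)$ by Observation~\ref{betti}. Hence multiplication by $c$ sends the class of $g_t$ to the class of $z^t$, and it sends the identity element of a copy of $Z$ to the class of $z_0$ in that copy. These cycles represent a basis of $\HH_1(\XX\oplus\ZZ)$, and they remain independent in $\HH_1(G^+)$ by Proposition~\ref{pair}(a). This proves the first assertion of (b). The second is its dual, because $c$ is self-adjoint.

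We prove (c). Fix one copy of $Z$, with identity element $1$, and let $t$ range over the indices with $z^t$ in this copy. Every relation $\sum_lz_{0,l}f_l=0$ in $A$ is a combination of Koszul relations; so it implies $\sum_lz^t_lf_l=0$ in $Z$. Therefore there is a functional $\omega_t$ on $A_{2d_0}$ with
$$\omega_t(z_{0,l}f)=\phi(z^t_lf)\quad\text{for all $f\in A_{d_0}$ and all $l$}.$$
Extend $\omega_t$ by zero to $A/\mathfrak a^{d+1}$, and define $\omega\in G$ by $\langle\omega,g\rangle=\sum_t\omega_t(\psi_t(g))$. Then $\omega\in G^-$ and $z_{0,l}\omega={\alpha'_l}^*(1)$. Also, $\omega\in G'$ because $d<2d-2d_0$. By (\ref{kill}), the element $\sigma=1+\omega$ satisfies $c_l\sigma=z_{0,l}\cdot1+{\alpha_l'}^*(1)=z_{0,l}\sigma$.
\end{proof}

\section{Two families of curves on a hypersurface.}\label{curves}

\begin{data}\label{H}
Let $s$ be a positive integer and $\Hyp=\kk[x,y,u,v]/(x^su+y^sv)$. Write $\TT_i(-)$ for $\Tor_i^{\Hyp}(-,\Hyp/(x,y))$. Let $\gamma=(\gamma_1,\gamma_2)$ be a pair of polynomials in $x,y$, without constant terms, such that $q_\gamma=x\gamma_1+y\gamma_2$ is not zero. The \emph{curve} of $\gamma$ is the $\Hyp$-algebra
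$$C_\gamma=\kk[[x,y]]/(q_\gamma(x^s,y^s)),\quad\text{on which $(u,v)$ acts as $\gamma(x^s,y^s)$}.$$
A \emph{marked curve} is a curve $C$ together with an element $a\in\{x,y,x+y\}$ which is regular on $C$. Its \emph{type} is the pair which consists of $a$ and the quotient ring $C/(a^s)$ of $\Hyp$.
\end{data}

The curve $C_\gamma$ is the quotient of the completion of $\Hyp$ by a regular sequence of length two, and this sequence becomes $u,v$ modulo $(x,y)$. Therefore
\begin{equation}\label{one}
\TT_0(C_\gamma)=\kk\quad\text{and}\quad\TT_i(C_\gamma)=0\quad\text{for $0<i$}.
\end{equation}
This is true no matter how many branches $C_\gamma$ has. We exploit that fact by assembling one set of branches into many curves, and also into few curves.

\begin{proposition}\label{families}
For each $0<\epsilon$ there are finite non-empty families $\mathcal C$ and $\mathcal C'$ of marked curves, with direct sums $L$ and $L'$, such that
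\begin{enumerate}[\rm(a)]
\item each of $L$ and $L'$ embeds in the other with cokernel of finite length; and
\item each type occurs in $\mathcal C'$ at most $\epsilon$ times as often as it occurs in $\mathcal C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose an integer $r$ with $2\le r$ and $8\le\epsilon r$, and choose distinct non-zero scalars $\lambda_1,\dots,\lambda_r$. Put
$$f_i=x-\lambda_iy^2,\quad g_i=y+x^{r-1}f_i,\quad f=\textstyle\prod_i f_i,\quad\text{and}\quad g=\prod_i g_i.$$
The elements $x,y,f_i,g_i$ are pairwise non-associate primes of $\kk[[x,y]]$. Consider the following pairs, where $1\le i\le r$.
$$\begin{array}{l|c|c}
\qquad\gamma&q_\gamma&\text{mark}\\ \hline
\rho_i=(g_i,\,-\lambda_iyg_i)&f_ig_i&y\\
\rho_0=(y-f(0,y),\,-g(x,0))&xy\cdot\text{unit}&x+y\\
\kappa_1=(0,\,-g)&-yg&x\\
\kappa_2=(y-f,\,-x)&-xf&y
\end{array}$$
Observe that
\begin{align*}
\rho_i&\equiv(0,0)\equiv\kappa_1\pmod{g_i},&\rho_0&\equiv\kappa_1\pmod y,\\
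\rho_i&\equiv(y,-x)\equiv\kappa_2\pmod{f_i},&\rho_0&\equiv\kappa_2\pmod x.
\end{align*}
Suppose, for the moment, that $s=1$. All of these curves are reduced, and the congruences show that $\bigoplus_{i=0}^rC_{\rho_i}$ and $C_{\kappa_1}\oplus C_{\kappa_2}$ have the same $2r+2$ branches, each occurring once. After $x+y$ is inverted, both modules become the product of the fraction fields of these branches. Clear denominators to embed either module in the other with cokernel of finite length. The same conclusion holds for every $s$, by way of the finite flat base change $x\mapsto x^s$, $y\mapsto y^s$.

The operations
$$(\pi\gamma)(x,y)=(-\gamma_2(y,x),-\gamma_1(y,x))\quad\text{and}\quad\tau\gamma=(y,-x)-\gamma$$
are commuting involutions. They are induced by automorphisms of $\Hyp$; the first interchanges $x$ and $y$, and the second fixes them. Thus they generate a group of order four which acts on marked curves and on types. Let $\mathcal C$ consist of the $4(r+1)$ translates of $\rho_0,\dots,\rho_r$, and let $\mathcal C'$ consist of the eight translates of $\kappa_1,\kappa_2$. Assertion (a) follows from the preceding paragraph.

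For $1\le i\le r$ one has $\rho_i(x,0)=(x^r,0)$; hence
$$\kappa_1(0,y)=(0,-y^r)=(\pi\rho_i)(0,y)\quad\text{and}\quad\kappa_2(x,0)=(-x^r,-x)=(\tau\rho_i)(x,0).$$
The ring $C_\gamma/(x^s)$ depends only on $\gamma(0,y)$, and $C_\gamma/(y^s)$ depends only on $\gamma(x,0)$. So $\kappa_1$ has the type of $\pi\rho_i$, and $\kappa_2$ has the type of $\tau\rho_i$. Each type which occurs in $\mathcal C'$ therefore occurs at least $r$ times in $\mathcal C$. This proves (b).
\end{proof}

\begin{data}\label{Q}
Take $s$ and $B$ from Data~\ref{G}. Let $Q=\Hyp\t\Hyp\t\Hyp$, with variables $x_l,y_l,u_l,v_l$ for $1\le l\le3$. Let $\mathfrak F$ be the Tate resolution of $Q/(x_l,y_l)_l$ from \ref{tate}, with exterior variables $X_l,Y_l$ and cycles
$$e_l=x_l^{s-1}u_lX_l+y_l^{s-1}v_lY_l.$$
For $Q$-modules we write $\TT_i(-)=\HH_i(\mathfrak F\t_Q-)$. The K\"unneth formula computes these functors on a tensor product of three $\Hyp$-modules.

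Let $\theta$ be a triple of types, represented by marked curves $C_l$ with marks $\xi_lx+\eta_ly$. Let $a_l\in A$ act on $C_l$ as the mark. The $Q$-algebra $B_\theta=\bigotimes_lC_l/(a_l^s)$ is a free $B$-module. Hence $Y\mapsto Y_\theta=Y\t_BB_\theta$ is an exact functor from $B$-modules to $Q$-modules.
\end{data}

\begin{lemma}\label{transfer}
Let $Y$ be a finitely generated $B$-module. Send the $l^{\text{th}}$ exterior variable of the Koszul complex on $a$ to $\xi_lX_l+\eta_lY_l$. The resulting map of complexes induces natural isomorphisms $\HH_i(Y)\cong\TT_i(Y_\theta)$.
\end{lemma}

\begin{proof}
By induction on length it suffices to treat $Y=\kk$, and by the K\"unneth formula it suffices to treat one factor. Apply (\ref{one}) to $0\to C_l\xrightarrow{a_l}C_l\to C_l/(a_l)\to0$. One finds that $1$ and $\xi_lX_l+\eta_lY_l$ represent a basis of $\TT_\bullet(C_l/(a_l))$.
\end{proof}

\begin{proposition}\label{cube}
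There are $Q$-modules of finite length and homomorphisms
$$D_1\oplus D_3\xrightarrow{(j_1,j_3)}U\xrightarrow{(p_0,p_2)}D_0\oplus D_2,$$
the first injective and the second surjective, whose composition is zero, such that the following statements hold for $V=\ker p_2/\im j_1$.
\begin{enumerate}[\rm(a)]
\item One has $D_0\cong D_3\cong\bigoplus_\theta B_\theta^{n_\theta}$ and $D_1\cong D_2\cong\bigoplus_\theta B_\theta^{m_\theta}$, where $\theta$ ranges over a finite non-empty set and each pair $(n_\theta,m_\theta)$ is as in Data~{\rm\ref{G}}.
\item The spaces $\TT_0(V)$ and $\TT_3(V)$ have dimension $\sum_\theta n_\theta$.
\item The connecting maps $\TT_1(V)\to\TT_0(D_1)$ and $\TT_3(D_2)\to\TT_2(V)$ are bijective.
\item If $4\le i$, then $\TT_i(V)=0=\TT_i(V/D_3)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{families} with $\epsilon=1/(24\beta)$. Let $a$ denote the endomorphism of $L$, or of $L'$, which acts on each curve as its mark. Form the chain
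$$L_0=L\ \supset\ L_1=a^sL\ \supset\ L_2=a^{2s}L\ \supset\ L_3\ \supset\ L_4=a^sL_3\ \supset\ L_5=a^{2s}L_3,$$
where $L_3$ is a copy of $L'$ of finite colength in $L_2\cong L$, and $L_4$ and $L_5$ are formed with the marks of $L'$. Put $E_i=L_i/L_{i+1}$ and $E=L_1/L_4$. By (\ref{one}), the functors $\TT_{\ge2}$ vanish on $E$ and on each $E_i$. The inclusion $L_{i+1}\subset L_i$ induces zero on $\TT_0$ when $i\ne2$. It follows that the natural maps and connecting maps
\begin{equation}\label{four}
\TT_1(E_0)\to\TT_0(E)\to\TT_0(E_1)\quad\text{and}\quad\TT_1(E_3)\to\TT_1(E)\to\TT_0(E_4)
\end{equation}
are bijective. Indeed, the first three spaces are identified with $\TT_0(L_1)$, and the last three with $\TT_0(L_4)$.

Split the filtration of $L_0/L_5$ over $\kk$. The module $(L_0/L_5)^{\t3}$ becomes the direct sum of the vector spaces $E_{i_1}\t E_{i_2}\t E_{i_3}$, indexed by the partially ordered set $\{0,\dots,4\}^3$. Upward closed sets of indices give submodules. Thus each order-convex set $\Sigma$ gives a subquotient $E_\Sigma$. A subset which is upward closed in $\Sigma$ gives a submodule of $E_\Sigma$, and its complement in $\Sigma$ gives the quotient.

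Let $\Sigma_1$ and $\Sigma_2$ be the sets of permutations of $(4,1,1)$ and of $(0,3,3)$, respectively. The set
$$\Sigma=\{1,2,3\}^3\cup\Sigma_1\cup\Sigma_2$$
is order-convex. Its maximal elements are $(3,3,3)$ and the members of $\Sigma_1$. Its minimal elements are $(1,1,1)$ and the members of $\Sigma_2$. Put
$$U=E_\Sigma,\quad D_0=E_1^{\t3},\quad D_1=E_{\Sigma_1},\quad D_2=E_{\Sigma_2},\quad\text{and}\quad D_3=E_3^{\t3},$$
with the natural inclusion and projection. Then $V=E^{\t3}$. Assertion (d) holds because $V$ and $V/D_3$ are filtered by modules $E_{i_1}\t E_{i_2}\t E_{i_3}$. Also, (\ref{four}) gives $\TT_0(V)\cong\TT_0(D_0)$ and $\TT_3(D_3)\cong\TT_3(V)$.

The module $\ker p_2$ maps onto $(L_1/L_5)\t E_1\t E_1$. Consequently, the $(4,1,1)$-component of the first map of (c) is the tensor product of the connecting map $\TT_1(E)\to\TT_0(E_4)$ and two copies of $\TT_0(E)\to\TT_0(E_1)$. It is bijective on the summand $\TT_1(E)\t\TT_0(E)\t\TT_0(E)$ of $\TT_1(V)$, and it is zero on the other two summands. In the same way, $U/\im j_1$ contains $(L_0/L_4)\t E_3\t E_3$; so the second map of (c) carries $\TT_3(E_0\t E_3\t E_3)$ bijectively onto the summand $\TT_0(E)\t\TT_1(E)\t\TT_1(E)$ of $\TT_2(V)$. Permute the factors to obtain (c).

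Finally, repeat the construction with $L$ and $L'$ interchanged, and form the direct sum of the two results. If the $l^{\text{th}}$ type of $\theta$ occurs $r_l$ times in $\mathcal C$ and $r_l'$ times in $\mathcal C'$, then we obtain the decompositions of (a) with
$$n_\theta=r_1r_2r_3+r_1'r_2'r_3'\quad\text{and}\quad m_\theta=\textstyle\prod_l(r_l+r_l')-n_\theta.$$
Thus $m_\theta\le6\epsilon\, r_1r_2r_3\le n_\theta/(4\beta)$. Take the direct sum of $\beta_0-1$ copies to arrange the divisibility. Now (a)--(d) all hold.
\end{proof}

\section{The main theorem.}\label{mainsection}

\begin{data}\label{R}
Let $Q$ be as in Data~\ref{Q}, and let $\Ring$ be the localization, at the ideal of the variables, of
$$Q[u_1',v_1',u_2',v_2',u_3',v_3']\Big/\Big(\textstyle\sum_l(x_lu_l'+y_lv_l')\Big).$$
The four defining equations form a regular sequence; so $\Ring$ is a complete intersection of codimension $4$ and dimension $14$. Let $\II=(x_l,y_l)_l$ and $N=\Ring/\II$. The ring $N$ is regular of dimension $12$. Let $K$ be the Koszul complex on the six generators of $\II$, put $e_4=\sum_l(u_l'X_l+v_l'Y_l)$, and let $\PP$ be the Tate complex on $e_1,\dots,e_4$. By \ref{tate}, $\PP$ is a resolution of $N$ by free $\Ring$-modules.
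\end{data}

We first construct a module, and then we convert the module into a ring.

\begin{construction}\label{glue}
Begin with the modules of Proposition~\ref{cube}. For each $\theta$, form the modules of Data~\ref{G} and the operators of Proposition~\ref{gadget} for the pair $(n_\theta,m_\theta)$. Apply $(-)_\theta$, and take the direct sum over $\theta$. We continue to write $G$, $G^-$, and $G^+$ for the sums, and we write $n$, $m$, $\nu$, and $h$ for the sums of the corresponding integers. Let $Y'$ collect the summands which come from $X$ and $Z$, and let $Y''$ collect those which come from $X^\vee$. Since $B^\vee\cong B$, we have maps $\iota:D_1\to Y'$ and $\iota^\vee:Y''\to D_2$, and
$$G^-=Y'\oplus\ker\iota^\vee\oplus D_3\quad\text{and}\quad G^+=D_0\oplus\coker\iota\oplus Y''.$$
Define $M$ to be the homology of the complex
$$D_1\xrightarrow{(j_1,-\iota,0)}U\oplus Y'\oplus Y''\xrightarrow{(p_2,0,-\iota^\vee)}D_2.$$
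The maps $j_3$ and $p_0$ induce an injection $G^-\to M$ and a surjection $M\to G^+$. Their composition is the natural map $G^-\to G\to G^+$, because $p_0j_3=0$.

Let $c_{l,\theta}$ be the endomorphism $M\to G^+\to G^-\to M$, where the middle map is $(\tilde c_l)_\theta$ on the summand indexed by $\theta$ and is zero on the other summands. A product of these endomorphisms is computed through the map $G^-\to G^+$, exactly as it is on $G$. So the $c_{l,\theta}$ commute and are nilpotent. Let $\xi_{l,\theta}x+\eta_{l,\theta}y$ be the marks of $\theta$, and let
$$u_l'\ \text{ act as }\ \textstyle\sum_\theta\xi_{l,\theta}c_{l,\theta}\quad\text{and}\quad v_l'\ \text{ act as }\ \sum_\theta\eta_{l,\theta}c_{l,\theta}.$$
The equation $a\cdot c=0$ shows that $M$ is now an $\Ring$-module of finite length. The same formulas make $G^-$ and $G^+$ into $\Ring$-modules, and the maps $G^-\to M\to G^+$ are $\Ring$-linear.
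\end{construction}

\begin{proposition}\label{module}
The module $M$ of Construction~{\rm\ref{glue}} has the following properties.
\begin{enumerate}[\rm(a)]
\item $\Tor_i^{\Ring}(M,N)$ is non-zero exactly when $i$ is $0$ or $2$.
\item Each class in $\HH_2(\PP\t_{\Ring}M)$ is represented by a cycle of $K\t_{\Ring}M$.
\item There are a regular sequence $t_1,\dots,t_{12}$ in $\Ring$, which maps onto the list of variables of $N$, and an element $\sigma\in M\setminus\II M$, such that $t_i\sigma=0$ for all $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
There is a filtration $Y'\subseteq M'\subseteq M$ by $Q$-modules, with $M'/Y'=V$ and $M/M'=Y''$. In particular, $\TT_i(M)=0$ for $4\le i$. We claim that
\begin{equation}\label{bound}
\dim\TT_i(M)\le h\quad\text{for $0\le i\le3$}.
\end{equation}
By Lemma~\ref{transfer} and Observation~\ref{betti}, the spaces $\TT_i(Y')$ and $\TT_i(Y'')$ have dimensions $2m+\nu$ and $2m$ when $i$ is $0$ or $3$. When $i$ is $1$ or $2$, their dimensions add to $4\beta m+\beta_0\nu=h$.

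The extension $M'$ of $V$ by $Y'$ is the pushout of $\ker p_2$ along $\iota$. Its connecting map is the composition $\TT_1(V)\cong\TT_0(D_1)\to\TT_0(Y')$, which is injective of rank $m$. Thus
$$\dim\TT_0(M')=n+m+\nu\quad\text{and}\quad\dim\TT_1(M')\le\dim\TT_1(Y').$$
This gives (\ref{bound}) for $i=0,1$. The extension $M/Y'$ of $Y''$ by $V$ is the pullback of $U/\im j_1$ along $\iota^\vee$. Its connecting map $\TT_3(Y'')\to\TT_3(D_2)\cong\TT_2(V)$ is surjective of rank $m$. Thus
$$\dim\TT_3(M/Y')\le n+m\quad\text{and}\quad\dim\TT_2(M/Y')\le\dim\TT_2(Y'').$$
This gives (\ref{bound}) for $i=2,3$.

Multiplication by the cycle $e_4$ induces maps $\TT_i\to\TT_{i+1}$ on $\Ring$-modules. On $G^-$ and $G^+$, Lemma~\ref{transfer} identifies these maps with multiplication by $c$. The map $\TT_0(M)\to\TT_0(G^+)$ is surjective. The map $\TT_3(G^-)\to\TT_3(M)$ is injective; indeed, $M/G^-$ is an extension of $Y''/\ker\iota^\vee$ by $V/D_3$, and therefore $\TT_4(M/G^-)=0$. By Proposition~\ref{gadget}(b), both compositions
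$$\TT_0(M)\xrightarrow{e_4}\TT_1(M)\to\TT_1(G^+)\quad\text{and}\quad\TT_2(G^-)\to\TT_2(M)\xrightarrow{e_4}\TT_3(M)$$
have rank $h$. In view of (\ref{bound}), the two maps labeled $e_4$ are isomorphisms between spaces of dimension $h$, and $\TT_2(G^-)\to\TT_2(M)$ is surjective. Multiplication by $e_4$ is zero on $\TT_1(M)$ because $e_4^2=0$.

Filter $\PP\t_{\Ring}M=\bigoplus_j(\mathfrak F\t_QM)w_4^{(j)}$ by $j$. The first differential of the associated spectral sequence is
$$e_4:\TT_i(M)w_4^{(j)}\to\TT_{i+1}(M)w_4^{(j-1)}.$$
The only terms which survive are $\TT_0(M)w_4^{(0)}$ and $\TT_2(M)w_4^{(0)}$. This proves (a). It also proves (b), because the classes of $\TT_2(G^-)$ are represented by Koszul cycles, by Lemma~\ref{transfer}.

To prove (c), fix one $\theta$, represented by the curves of the pairs $\gamma^{(l)}$ with marks $\xi_lx+\eta_ly$. Identify $a_l$ with $\xi_lx_l+\eta_ly_l$. Let $\sigma\in G^-\subseteq M$ be the element which Proposition~\ref{gadget}(c) provides in the summand indexed by $\theta$. It is not in $\II M$, because its image in $\TT_0(G^+)$ is not zero. It is killed by the twelve elements
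$$u_l-\gamma_1^{(l)}(x_l^s,y_l^s),\quad v_l-\gamma^{(l)}_2(x_l^s,y_l^s),\quad u_l'-\xi_lz_{0,l},\quad v_l'-\eta_lz_{0,l};$$
call them $t_1,\dots,t_{12}$. The completed tensor product of the three curves is finite and free over $\kk[[a_1,a_2,a_3]]$, and the completion of $\Ring/(t)$ is its quotient by the non-zero form $a\cdot z_0$. Hence $\dim\Ring/(t)=2$, and the sequence $t$ is regular.
\end{proof}

\begin{theorem}\label{main}
In the setting of Data~{\rm\ref{R}}, there is a Gorenstein local $\Ring$-algebra $R$, of finite length over $\Ring$ and with residue field $\kk$, such that the following statements hold for $I=\II R$.
\begin{enumerate}[\rm(a)]
\item The projective dimension of $R$ over $\Ring$ is finite.
\item There are isomorphisms of $R$-modules
$$\Tor_i^{\Ring}(R,N)\cong\begin{cases}R/I&\text{if $i=0$,}\\(R/I)^\vee&\text{if $i=2$, and}\\0&\text{otherwise.}\end{cases}$$
\item The classes of $e_1,\dots,e_4$ form a basis of $\HH_1(K\t_{\Ring}R)$ over $R/I$.
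\end{enumerate}
\end{theorem}

\begin{proof}
Take $M$, $t$, and $\sigma$ from Proposition~\ref{module}. The ideal $(t)+\II\cdot\ann M$ is primary to the maximal ideal; so we may choose $b_1,b_2$ in $\II\cdot\ann M$ such that $t,b_1,b_2$ is a system of parameters for $\Ring$. Let $\mathfrak n=(t,b_1,b_2)$. Choose $\tilde b_i\in K_1$, with coefficients in $\ann M$, such that $\partial\tilde b_i=b_i$.

The ring $\Ring$ is flat over the localized polynomial ring on $t,b_1,b_2$, and $N$ is the quotient of that polynomial ring by $(b_1,b_2)$. Therefore the elements $\tilde b_i$ induce isomorphisms
\begin{equation}\label{flat}
\HH_i\big(b_1,b_2;\kk[t,b]/(t,b)^j\big)\cong\Tor_i^{\Ring}(\Ring/\mathfrak n^j,N).
\end{equation}
The Koszul homology on the left is zero for $3\le i$. For $i=1,2$, it is represented by cycles whose coefficients have degree exactly $j-1$. Consequently, $\Ring/\mathfrak n^{j+1}\to\Ring/\mathfrak n^j$ induces zero on $\Tor_1^{\Ring}(-,N)$, and the connecting map
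\begin{equation}\label{conn}
\Tor_1^{\Ring}(\Ring/\mathfrak n^j,N)\to(\mathfrak n^j/\mathfrak n^{j+1})\t_{\Ring}N
\end{equation}
is injective.

Fix a positive $j$ with $\mathfrak n^jM=0$. The module $\mathfrak n^j/\mathfrak n^{j+1}$ is free over $\Ring/\mathfrak n$, say of rank $r$. The map $\Ring/\mathfrak n\to M$ which sends $1$ to $\sigma$ is injective after tensoring with $N$, because $\Ring/(\mathfrak n+\II)=\kk$ and $\sigma\notin\II M$. Use $r$ copies of it to define
$$\varphi:\mathfrak n^j\to\mathfrak n^j/\mathfrak n^{j+1}\to M^r.$$
The set $\{(g,-\varphi(g))\mid g\in\mathfrak n^j\}$ is an ideal of the trivial extension $\Ring\ltimes M^r$, because $\mathfrak n^jM=0$. Let $R_0$ be the quotient ring. It is local, and there is an exact sequence
$$0\to M^r\to R_0\to\Ring/\mathfrak n^j\to0.$$
The connecting map $\Tor_1^{\Ring}(\Ring/\mathfrak n^j,N)\to M^r\t_{\Ring}N$ is (\ref{conn}) followed by an injection. Hence Proposition~\ref{module}(a) gives $\Tor_i^{\Ring}(R_0,N)=0$ for $i\ne0,2$. By Observation~\ref{dual}, the same is true for $R_0^\vee$. The trivial extension
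$$R=R_0\ltimes R_0^\vee$$
is a local ring with $R\cong R^\vee$; so it is Gorenstein. Assertions (a) and (b) now follow from Observation~\ref{dual}.

It remains to prove (c). By (\ref{flat}), $\Tor_2^{\Ring}(\Ring/\mathfrak n^j,N)$ is spanned by the classes of $g\tilde b_1\tilde b_2$, with $g\in\mathfrak n^{j-1}$. These elements are cycles in $K\t_{\Ring}R_0$, because $gb_i$ lies in $M^r\subseteq R_0$ and the coefficients of $\tilde b_1$ and $\tilde b_2$ annihilate $M$. Together with Proposition~\ref{module}(b), this shows that a $\kk$-basis of $H=\Tor^{\Ring}_\bullet(R_0,N)$ can be represented by cycles of $K\t_{\Ring}R_0$.

Let $\Lambda$ be the exterior $\kk$-algebra on $e_1,\dots,e_4$. The chosen cycles give a map of differential graded $\Lambda$-modules $\Lambda\t H\to K\t_{\Ring}R_0$. Its mapping cone becomes exact when $w_1,\dots,w_4$ are adjoined. Adjoining these variables does not change the lowest non-zero homology of a complex; hence the cone was already exact. Write $\ell_i(-)=\dim\HH_i(K\t_{\Ring}-)$. Since $H$ is concentrated in degrees $0$ and $2$, we conclude that
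$$\ell_1(R_0)=4\ell_0(R_0)\quad\text{and}\quad\ell_5(R_0)=4\ell_6(R_0).$$
Self-duality of $K$ gives $\ell_i(R_0^\vee)=\ell_{6-i}(R_0)$. Therefore $\ell_1(R)=4\dim_{\kk}(R/I)$. On the other hand, the classes of $e_1,\dots,e_4$ generate $\HH_1(K\t_{\Ring}R)$, because $\HH_1(\PP\t_{\Ring}R)=0$. They must form a basis.
\end{proof}

\section{Application: Rigidity of Tor for modules of finite length.}

\begin{corollary}\label{nonrigid}
Over each infinite field there is a local complete intersection $\Ring'$ of codimension four, with a regular quotient $N'$ and an Artinian Gorenstein quotient $R$ of finite projective dimension, such that
$$\Tor_1^{\Ring'}(R,N')=0\quad\text{and}\quad\Tor_2^{\Ring'}(R,N')\ne0.$$
\end{corollary}

\begin{proof}
Take $R$ from Theorem~\ref{main}. Adjoin variables to $\Ring$, send them to generators of the maximal ideal of $R$, and localize. This gives a surjection $\Ring'\to R$. The ring $N'=\Ring'/\II\Ring'$ is regular, and $\Tor_i^{\Ring'}(R,N')=\Tor_i^{\Ring}(R,N)$ by flatness. The projective dimension is finite by Observation~\ref{dual}.
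\end{proof}

Both quotients can be made Artinian.

\begin{corollary}\label{points}
There is a two-dimensional local complete intersection $T$ with ideals $J_1$ and $J_2$ such that $T/J_1$ is an Artinian complete intersection, $T/J_2$ is Artinian Gorenstein, and $\Tor_i^T(T/J_1,T/J_2)$ is non-zero exactly when $i$ is $0$ or $2$. In particular, $J_1\cap J_2=J_1J_2$.
\end{corollary}

\begin{proof}
Consider $t_1,\dots,t_{12}$ together with the variables adjoined in the preceding proof. This sequence is regular on $\Ring'$, and it is a regular system of parameters for $N'$. Let $T$ be the quotient of $\Ring'$ by powers of these elements which annihilate $R$. Then $\dim T=2$, and $T\t^{\mathbf L}_{\Ring'}N'\simeq T/\II T$ is an Artinian complete intersection. It follows that $\Tor_i^T(T/\II T,R)\cong\Tor_i^{\Ring'}(N',R)$. Put $J_1=\II T$ and $J_2=\ker(T\to R)$.
\end{proof}

\begin{remark}\label{sharp}
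\begin{enumerate}[\rm(a)]
\item The difference $\dim\Ring'-\dim N'=2$ in Corollary~\ref{nonrigid} is as small as possible. If the difference is at most one, then Observation~\ref{dual} shows that $\Tor_2$ vanishes.
\item There is no positively graded example in which the difference is two. Indeed, the alternating sum of the Hilbert series of the modules $\Tor_i$ would be $\HH_R(z)\HH_{N'}(z)/\HH_{\Ring'}(z)$. This function vanishes at $z=1$; so the length of $\Tor_1$ would be the sum of the lengths of $\Tor_0$ and $\Tor_2$. This is the argument of Peskine and Szpiro \cite{PS74}.
\item Pham's counterexample to the Huneke--Wiegand conjecture \cite{Ph26} yields two Artinian Gorenstein quotients of a one-dimensional Gorenstein domain with $\Tor_1=0$. In Corollary~\ref{points} the ambient ring is a complete intersection and, in addition, $\Tor_i$ vanishes for all $3\le i$.
\end{enumerate}
\end{remark}

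\section{Application: The two-step Tate complex over an Artinian ring.}

\begin{corollary}\label{Tate}
Over each infinite field there is an Artinian Gorenstein local ring $R$ with an ideal $I$ such that
\begin{enumerate}[\rm(a)]
\item $\mu(I)=6$ and $K_1(I)$ is a free $R/I$-module of rank $4$; and
\item the two-step Tate complex $P$ of $I$ has $\HH_i(P)=0$ for $i\ne0,2$, and $\HH_2(P)$ is the canonical module of $R/I$.
\end{enumerate}
In particular, $P$ is exact in all large degrees, and $I$ is not a q.c.i.\ ideal.
\end{corollary}

\begin{proof}
Take $R$ and $I$ from Theorem~\ref{main}. The $1$-cycles of $K\t_{\Ring}R$ are generated by boundaries and by $e_1,\dots,e_4$. All of these have their coefficients in the maximal ideal; so the six generators of $I$ are minimal. Theorem~\ref{main}(c) gives (a), and it shows that $P=\PP\t_{\Ring}R$. Assertion (b) is now Theorem~\ref{main}(b), and the final assertion follows from \ref{KS}.
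\end{proof}

\begin{remark}
The ideal of Corollary~\ref{Tate} satisfies the left-hand inequality of (\ref{hyp}); so the right-hand inequality cannot be removed from \cite[Cor.~7.1]{KS18}. The ideal also satisfies $\mu(K_1(I))<\mu(I)-\grade I$. Thus the criterion which is recorded as \cite[Thm.~7.3]{KS18}, and attributed there to Lutz, does not hold for the minimal two-step Tate complex when its numerical hypothesis is a strict inequality. The case of equality is not affected. Finally, Zhang \cite{Zh14} studies a conjecture which predicts $\mu(I)\le\mu(K_1(I))$ in every Artinian local ring. That bound would have excluded the present example.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Au61} M. Auslander, \emph{Modules over unramified regular local rings}, Illinois J. Math. \textbf{5} (1961), 631--647.

\bibitem{AHS13} L. L. Avramov, I. B. Henriques, and L. M. \c{S}ega, \emph{Quasi-complete intersection homomorphisms}, Pure Appl. Math. Q. \textbf{9} (2013), 579--612.

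\bibitem{BMR98} A. Blanco, J. Majadas, and A. G. Rodicio, \emph{On the acyclicity of the Tate complex}, J. Pure Appl. Algebra \textbf{131} (1998), 125--132.

\bibitem{CT18} O. Celikbas and R. Takahashi, \emph{On the second rigidity theorem of Huneke and Wiegand}, arXiv:1805.02204.

\bibitem{DHM85} S. P. Dutta, M. Hochster, and J. E. McLaughlin, \emph{Modules of finite projective dimension with negative intersection multiplicities}, Invent. Math. \textbf{79} (1985), 253--291.

\bibitem{He93} R. C. Heitmann, \emph{A counterexample to the rigidity conjecture for rings}, Bull. Amer. Math. Soc. \textbf{29} (1993), 94--97.

\bibitem{Ia84} A. Iarrobino, \emph{Compressed algebras: Artin algebras having given socle degrees and maximal length}, Trans. Amer. Math. Soc. \textbf{285} (1984), 337--378.

\bibitem{KS18} A. R. Kustin and L. M. \c{S}ega, \emph{The structure of quasi-complete intersection ideals}, arXiv:1809.11094.

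\bibitem{Li66} S. Lichtenbaum, \emph{On the vanishing of Tor in regular local rings}, Illinois J. Math. \textbf{10} (1966), 220--226.

\bibitem{Ma26} L. Ma, \emph{Counterexamples to Peskine--Szpiro's conjectures on modules of finite projective dimension}, arXiv:2608.24018.

\bibitem{PS73} C. Peskine and L. Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES \textbf{42} (1973), 47--119.

\bibitem{PS74} C. Peskine and L. Szpiro, \emph{Syzygies et multiplicit\'es}, C. R. Acad. Sci. Paris S\'er. A \textbf{278} (1974), 1421--1424.

\bibitem{Ph26} S. Pham, \emph{A counterexample to the Huneke--Wiegand conjecture}, arXiv:2609.07615.

\bibitem{Sm87} W. Smoke, \emph{Perfect modules over Cohen--Macaulay local rings}, J. Algebra \textbf{106} (1987), 367--375.

\bibitem{T57} J. Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. \textbf{1} (1957), 14--27.

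\bibitem{Zh14} A. Z. Zhang, \emph{The number of generators of the first Koszul homology of an Artinian ring}, arXiv:1411.7096.

\end{thebibliography}

\end{document}
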